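\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}\ }
\DeclareMathOperator{\sgn}{sgn}

\title{\Large\textbf{Poiseuille Flow for the Boltzmann Equation\\ with a Force of Arbitrary Size}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The steady flow of a hard-sphere gas between two diffusely reflecting plates, driven by a constant force parallel to the plates, is studied on the basis of the nonlinear Boltzmann equation. Solutions were previously known for small forces. Here a positive solution, with bounded velocity moments of all orders, is constructed for every force $g>0$, every total mass, and arbitrary temperatures and tangential velocities of the plates.

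The response to a strong force is also determined. As $g\to\infty$, every solution has flow rate of exact order $\sqrt g$, while its pressure and kinetic energy are of exact order $g$.
\end{abstract}

\section{Introduction}

A rarefied gas fills the channel $0<x<1$ and is pushed along it by a constant acceleration $g$. In a steady state, the density $f(x,v)$ of molecules with velocity $v\in\R^3$ satisfies
\begin{equation}\label{BE}
v_1\,\partial_x f+g\,\partial_{v_2}f~=~Q(f,f),
\end{equation}
where $Q$ is the collision operator for hard spheres. Molecules are diffusely reflected by the walls, and the total mass is prescribed. This is the kinetic version of plane Poiseuille flow. It is a standard test of the limits of the Navier--Stokes equations, and has been widely studied by formal expansions and by numerical computation \cite{ATN,TSS}.

Solutions of \eqref{BE} were constructed by Esposito, Lebowitz and Marra \cite{ELM1}, who also derived the compressible Navier--Stokes equations in the hydrodynamic limit. Both the force and the Knudsen number are assumed to be small. Small differences between the temperatures and velocities of the walls were allowed in \cite{ELM2}, and other cross sections in \cite{DE}. The existence theorems in \cite{EGKM}, for general domains, and in \cite{CZ,DLY}, for Couette flow, are also perturbative.

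For large data, Arkeryd, Cercignani and Illner \cite{ACI} found measure-valued solutions in a slab, with a truncated collision kernel. Arkeryd and Nouri \cite{AN1,AN2} obtained $L^1$ solutions with a given weighted mass, by means of the entropy dissipation. In these papers there is no force. To our knowledge, the existence of Poiseuille flow has remained open whenever $g$ is not small.

The force raises a specific difficulty. It supplies energy at a rate proportional to the flow rate
\[
\Phi~\doteq~\int_0^1\!\!\int v_2\,f\,dv\,dx ,
\]
so that the balances of energy and entropy give no bound until $\Phi$ is under control. On the other hand, a molecule moving almost parallel to the walls is accelerated for a very long time. In the absence of collisions one actually has $\Phi=+\infty$. Moreover, collisions have no effect on a beam whose molecules share the same velocity. One must therefore show that the gas cannot organize itself into a fast, cold beam.

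Two theorems will be proved.
\begin{itemize}
\item For every $g>0$, every mass $M>0$, and all temperatures and tangential velocities of the walls, the problem has a positive solution. Its velocity moments of all orders are continuous up to the walls (Theorem~\ref{t:ex}). The collision kernel is not truncated.
\item For $g$ large, \emph{every} solution satisfies
\[
c\sqrt g~\le~\Phi~\le~C\sqrt g ,
\]
and its pressure and kinetic energy lie between $cg$ and $Cg$. The constants $c,C>0$ depend only on $M$ (Theorem~\ref{t:law}).
\end{itemize}

The proofs do not use the entropy. They rest on two estimates. The first is a Harnack inequality: for $\beta>1$, the values of $\int|v_1|^\beta f\,dv$ at any two points of the channel are comparable. The second exploits the force itself. Molecules with different normal velocities travel along transversal lines in the $(x,v_2)$ plane, and hence can have nearly equal velocities only on a short interval of $x$. This bounds the $L^2$ norm of the density and rules out cold beams.

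Transversality of characteristics is a classical source of bilinear estimates in one space dimension, see Tartar \cite{T}, Bony \cite{B} and Cercignani \cite{C2}. Here $v_2$ takes the role that time has in those works. We also use Carleman's observation \cite{Ca} that the gain term has bounded integrals over planes, and a Povzner inequality \cite{P}. As in \cite{ACI}, approximate solutions are found by a fixed point argument in a space of measures. The isotropy of the gain term, which enters our Harnack inequality, was recently used in \cite{CS} to control the tangential temperature in the time dependent BGK equation.

Section~2 sets up the boundary value problem. In Section~3 we prove the Harnack inequality and solve a regularized problem. Section~4 contains the two main a priori bounds. These yield the existence theorem in Section~5 and the square root law in Section~6.

For general background on boundary value problems in kinetic theory, see \cite{C1,S}. Stationary solutions are surveyed in \cite{EM}.

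\section{A model of force-driven channel flow}

Given two velocities $v,v_*$ and $\sigma\in\mathbb S^2$, we write $\jb v=(1+|v|^2)^{1/2}$ and
\[
w=v-v_*,\qquad \Omega=(1+|v|^2+|v_*|^2)^{1/2},\qquad v'=\frac{v+v_*}{2}+\frac{|w|}{2}\,\sigma .
\]
Notice that $|v'-v|\le|w|$ and $\jb{v'}\le\Omega$. For a function $\varphi$, let $\varphi_*=\varphi(v_*)$, and let $\overline\varphi(v,v_*)$ be the average of $\varphi(v')$ over $\sigma\in\mathbb S^2$. The hard-sphere operator is $Q(f,f)=Q^+-\nu f$, where
\begin{equation}\label{Q}
\int\varphi\,Q^+=\iint|w|\,\overline\varphi\,ff_*\,,\qquad\qquad \nu(x,v)=\int|w|\,f_*\,.
\end{equation}
Here and below the differentials $dv$, $dv_*$ are usually omitted.

The wall at $x=i$, $i\in\{0,1\}$, has temperature $T_i>0$ and velocity $U_i\in\{0\}\times\R^2$. Setting $\mu_i(v)=(2\pi T_i^2)^{-1}e^{-|v-U_i|^2/2T_i}$, diffuse reflection means that
\begin{equation}\label{BC}
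\begin{aligned}
f(0,v)&=J_0\,\mu_0(v)\quad\hbox{for }v_1>0,&\qquad J_0&=\int_{v_1<0}|v_1|\,f(0,v)\,dv,\\
f(1,v)&=J_1\,\mu_1(v)\quad\hbox{for }v_1<0,&\qquad J_1&=\int_{v_1>0}|v_1|\,f(1,v)\,dv.
\end{aligned}
\end{equation}
In addition, we prescribe the total mass
\begin{equation}\label{mass}
\int_0^1\!\!\int f\,dv\,dx~=~M~>~0.
\end{equation}
Since the width of the channel and the cross section have been normalized, $M$ is proportional to the inverse of the Knudsen number.

\begin{definition}\label{d:sol}
A \emph{solution} of the channel problem is a function $f\ge0$ which belongs to $C\bigl([0,1];L^1(\jb v^kdv)\bigr)$ for every $k$, satisfies \eqref{BE} in the sense of distributions, and satisfies \eqref{BC}--\eqref{mass}.
\end{definition}

The rescaling
\begin{equation}\label{scale}
f(x,v)\mapsto g^{3/2}f(x,\sqrt g\,v),\qquad T_i\mapsto T_i/g,\qquad U_i\mapsto U_i/\sqrt g
\end{equation}
preserves $M$ and reduces the problem to the case $g=1$. \emph{We assume $g=1$ in all proofs.}

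To regularize the transport term we shall use the speed
\[
a=a(v)~\doteq~v_1+\delta\sgn v_1,\qquad\qquad \delta\in[0,1].
\]
It satisfies $|a|\le2\jb v$. The next lemma contains what we need to know about a single collision.

\begin{lemma}\label{l:coll}
Let $\alpha>0$, $k\ge0$, and set $\psi=|a|^\alpha\jb v^k$, $\varphi=\psi\sgn v_1$. For $v\ne v_*$ with nonzero first components, the following holds with constants independent of $\delta$.
\begin{itemize}
\item[(i)] The component $v_1'$ is uniformly distributed on an interval of length $|w|$. Moreover,
\begin{equation}\label{low}
\overline\psi~\ge~c\,|w|^\alpha\,\Omega^k .
\end{equation}
\item[(ii)] For every $\eta>0$ there is a constant $C_\eta$ such that
\begin{equation}\label{key}
|w|\bigl(\psi+\psi_*+|\overline\varphi|\bigr)~\le~\eta\,|w|\,\overline\psi+C_\eta\bigl(|a|\psi+|a_*|\psi_*\bigr).
\end{equation}
\item[(iii)] If $k>2$ and $\zeta=\jb v^k$, then
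\begin{equation}\label{pov}
|w|\bigl(2\overline\zeta-\zeta-\zeta_*\bigr)\le C\bigl(\jb v^k\jb{v_*}+\jb v\jb{v_*}^k\bigr)-c\bigl(\jb v^{k+1}+\jb{v_*}^{k+1}\bigr).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\step1 The projection of $\sigma$ on any axis is uniform on $[-1,1]$. This gives the first claim, and shows that $|v_1'|\ge|w|/4$ with probability at least $1/2$. Let $V=(v+v_*)/2$. With probability at least $3/4$ one has $\sigma\cdot V\ge-|V|/2$, and then
\[
|v'|^2~\ge~|V|^2+\frac{|w|^2}4-\frac{|V||w|}2~\ge~\frac12\Bigl(|V|^2+\frac{|w|^2}4\Bigr)~=~\frac{|v|^2+|v_*|^2}{4}.
\]
Both events occur with probability at least $1/4$, proving \eqref{low}.

\step2 To prove \eqref{key}, assume $s\doteq|a|\ge|a_*|$ and let $\Lambda\ge1$ be a large constant.

Suppose first that $|w|>\Lambda s$. Then $\psi+\psi_*\le2\Lambda^{-\alpha}|w|^\alpha\Omega^k$. The law of $\tilde v=v'-V_1e_1$ is symmetric in the first coordinate, so $\varphi(\tilde v)$ has zero average. Since $|V_1|\le s$ and $\delta\le s$, we have
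\[
|a(v')-a(\tilde v)|\le3|w|/\Lambda,\qquad\qquad |\jb{v'}-\jb{\tilde v}|\le2\Omega/\Lambda .
\]
At both $v'$ and $\tilde v$, the pair $(a/|w|,\jb\cdot/\Omega)$ lies in $[-3,3]\times[0,3]$. On this rectangle the map $(p,q)\mapsto|p|^\alpha q^k\sgn p$ is uniformly continuous. Hence $|\overline\varphi|\le o(1)\,|w|^\alpha\Omega^k$ as $\Lambda\to\infty$. By \eqref{low}, we can fix $\Lambda$ so that $\psi+\psi_*+|\overline\varphi|\le\eta\overline\psi$.

If instead $|w|\le\Lambda s$, then $v_*$ and $v'$ lie within distance $\Lambda s\le2\Lambda\jb v$ of $v$. Therefore $\psi(v_*)+\psi(v')\le C_\Lambda\psi(v)$, and the left side of \eqref{key} is at most $C'_\Lambda\,s\,\psi(v)$.

\step3 When $v_*=0$, the ratio $|v'|^2/|v|^2$ is uniform on $[0,1]$. Thus, as $\jb{v_*}/\jb v\to0$, the left side of \eqref{pov} divided by $\jb v^{k+1}$ tends to $\frac4{k+2}-1<0$. This proves \eqref{pov} when $\jb{v_*}/\jb v$ is small and, by symmetry, when it is large. In the remaining case all terms are $O(\jb v^k\jb{v_*})$, and it suffices to take $C$ large.
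\end{proof}

\section{A regularized problem}

Let $\kappa(x,v,v_*)\in[0,1]$ be a continuous function, symmetric in $v,v_*$. From now on, $Q^+$ and $\nu$ are defined by \eqref{Q} with $\kappa|w|$ in place of $|w|$. We allow $f(x)$ to be a nonnegative measure, keeping the same notation for integrals, and set
\[
\rho_k=\int\jb v^kf,\qquad m_{\beta,k}=\int|a|^\beta\jb v^kf,\qquad D_{\beta,k}=\iint\kappa\,|w|^\beta\,\Omega^kff_*\,.
\]
These are functions of $x$. We abbreviate $\rho=\rho_0$, $m_\beta=m_{\beta,0}$, $D_\beta=D_{\beta,0}$. By the \emph{marginal} of a measure we mean the density of its projection on the $v_1$-axis. By Lemma~\ref{l:coll}(i),
\begin{equation}\label{marg}
\hbox{the marginals of $Q^+(x)$ and $\jb v^kQ^+(x)$ are bounded by $\rho^2$ and $C_k\,\rho\,\rho_k$\,.}
\end{equation}

Every free flight starts at a collision or at a wall. The starting points $(z,v)$ are described by the \emph{source measure}
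\[
\Gamma~\doteq~Q^+(z)\,dz+J_0\,\boldsymbol\delta_{z=0}\otimes v_1^+\mu_0\,dv+J_1\,\boldsymbol\delta_{z=1}\otimes v_1^-\mu_1\,dv ,
\]
where $\boldsymbol\delta$ is a Dirac mass and $v_1^\pm=\max\{\pm v_1,0\}$. By \eqref{marg}, $\Gamma$ gives no mass to $\{v_1=0\}$.

\begin{definition}
A \emph{$(\delta,\kappa)$-solution} is a weakly continuous family of nonnegative measures $f(x)$, with every $\rho_k$ bounded on $[0,1]$, together with numbers $J_0,J_1\ge0$, such that \eqref{mass} holds, $\int a f(x)=0$ for all $x$, and
\begin{equation}\label{duh}
\int\varphi\,f(x)=\int_{t\ge0}\varphi(v+te_2)\,\exp\Bigl\{-\int_0^t\nu(z+sa,\,v+se_2)\,ds\Bigr\}\,\frac{d\Gamma(z,v)}{|a|},\qquad t\doteq\frac{x-z}{a},
\end{equation}
for all $x\in[0,1]$ and all Borel functions $\varphi\ge0$.
\end{definition}

By integration along characteristics, a solution in the sense of Definition~\ref{d:sol} is a $(0,1)$-solution. Let $\varphi$ be a Borel function, $C^1$ in $v_2$, such that $\varphi$ and $\partial_{v_2}\varphi$ have polynomial growth. By \eqref{duh} and Fubini's theorem, $\int a\varphi f$ is absolutely continuous on $[0,1]$, and
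\begin{equation}\label{weak}
\frac d{dx}\int a\,\varphi\,f~=~\int\partial_{v_2}\varphi\,f+\iint\kappa\,|w|\Bigl(\overline\varphi-\frac{\varphi+\varphi_*}2\Bigr)ff_*\,.
\end{equation}
The choice $\varphi=|v|^2$ gives the energy balance
\begin{equation}\label{en}
\E~\doteq~\sum_{i=0,1}\int|a|\,|v|^2f(i)~=~2\I+2\Phi,\qquad\qquad \I~\doteq~\sum_{i=0,1}J_i\,(4T_i+|U_i|^2).
\end{equation}
Here $\I$ is the part of $\E$ emitted by the walls. We shall also use the relations
\begin{equation}\label{wall}
|\Phi|\le A\doteq\int_0^1\rho_1\,dx,\qquad m_1(i)=2J_i,\qquad m_\beta(i)\ge c_\beta\,J_i\,T_i^{(\beta-1)/2}\quad(\beta\ge1).
\end{equation}

\begin{lemma}[Harnack inequality]\label{l:H}
Let $\beta>1$ and $k\ge0$. Every $(\delta,\kappa)$-solution satisfies
\begin{equation}\label{H}
\max_{[0,1]}m_{\beta,k}+\int_0^1D_{\beta,k}\,dx~\le~C\Bigl(\min_{[0,1]}m_{\beta,k}+k\int_0^1m_{\beta-1,k-1}\,dx\Bigr),
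\end{equation}
where $C$ depends only on $\beta$, $k$ and $M$.
\end{lemma}

\begin{proof}
\step1 Let $\psi,\varphi$ be as in Lemma~\ref{l:coll}, with $\alpha=\beta-1$. Write $m=m_{\beta,k}$, $S=k\int_0^1m_{\beta-1,k-1}\,dx$, and
\[
G=\iint\kappa|w|\,\overline\psi\,ff_*,\qquad G^\flat=\iint\kappa|w|\,|\overline\varphi|\,ff_*,\qquad L=\iint\kappa|w|\,\psi\,ff_*\,.
\]
Integrating \eqref{key} with $\eta=1/16$, we obtain
\begin{equation}\label{GL}
2L+G^\flat~\le~\frac G{16}+2C_\eta\,\rho\,m .
\end{equation}

\step2 Consider a closed interval $I$ such that $C_\eta\int_I\rho\,dx\le1/16$, and let $m^*=\max_Im$. Using $\psi$ in \eqref{weak}, we find $\int_I(G-L)\,dx\le2m^*+S$. Together with \eqref{GL}, this yields
\begin{equation}\label{G}
\int_IG\,dx~\le~5m^*+2S .
\end{equation}
Next, use $\varphi$ in \eqref{weak}. Since $\int a\varphi f=m$, it follows that
\[
m^*-\min_Im~\le~S+\int_I(L+G^\flat)\,dx~\le~S+\frac{5m^*+2S}{16}+\frac{m^*}8~\le~\frac{m^*}2+2S .
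\]
Hence $m^*\le2\min_Im+4S$.

\step3 By \eqref{mass}, $[0,1]$ is the union of at most $1+16C_\eta M$ consecutive intervals of this type. Chaining the last inequality gives the bound on $\max m$. The bound on $\int D_{\beta,k}\,dx$ then follows from \eqref{G} and \eqref{low}.
\end{proof}

For $R\ge1$, let $\chi(v)\in[0,1]$ be a smooth function, equal to $1$ for $|v|\le R$ and to $0$ for $|v|\ge2R$. Set $b(v)=\jb v+a^2$.

\begin{lemma}\label{l:app}
For every $\delta\in(0,1/2]$ there exist $R\ge\delta^{-4}$ and a $(\delta,\kappa)$-solution with $\kappa=\chi\chi_*$ such that, for all $x\in[0,1]$,
\begin{equation}\label{tail}
\int_{|v|>R/2}b\,f~\le~\delta,\qquad\qquad\iint(1-\kappa)\,b\,b_*\,ff_*~\le~\delta .
\end{equation}
\end{lemma}

\begin{proof}
\step1 Fix $R\ge1$. Let $h(x)$ be a weakly continuous family of nonnegative measures on the ball $\{|v|\le2R\}$. Setting $\lambda(x)=\min\{1,R^2(\int h)^{-2}\}$, define $Q^+$ and $\nu$ by
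\[
\int\varphi\,Q^+=\lambda\iint|w|\,\overline\varphi\,hh_*\,,\qquad\qquad\nu=\lambda\,\chi(v)\int|w|\,h_*\,.
\]
Then $\int Q^+\le4R^3$ and $\nu\le4R^2$. Given $J_0,J_1\ge0$, define $f$ by \eqref{duh} and call $M_f$ its total mass. Since $\nu$ is bounded, there is a constant $J^*$, independent of $h$ and $J_1$, such that $J_0=J^*$ implies $M_f>M$. Consider the map $(h,J_0,J_1)\mapsto(\hat h,\hat J_0,\hat J_1)$, where
\[
\hat h=\chi f,\qquad \hat J_0=\min\bigl\{J^*,\,(J_0+M-M_f)^+\bigr\},\qquad \hat J_1=\int_{v_1>0}a\,f(1).
\]
It preserves the constraints $J_0\in[0,J^*]$, $J_1\in[0,J^*+4R^3]$. Under these constraints, \eqref{duh} and the inequality $|a|\ge\delta$ show that $\hat h(x)$ has bounded mass and is Lipschitz continuous in $x$ for the norm dual to $C^1$, with bounds independent of $h$. The families obeying these bounds form a convex set, which is compact by Ascoli's theorem.

The map is continuous on this set. Indeed, if $h_n\to h$, then $\nu_n\to\nu$ uniformly and $Q_n^+(z)\to Q^+(z)$ weakly for every $z$. For bounded continuous $\varphi$ and $z\neq x$, the integrand in \eqref{duh} is bounded, and continuous outside the plane $\{v_1=0\}$. This plane is a null set for $Q^+(z)$. Hence $\hat h_n(x)\to\hat h(x)$ for every $x$, and $\hat J_0,\hat J_1$ converge as well. Schauder's theorem now provides a fixed point.

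\step2 At the fixed point, \eqref{duh} holds with $\kappa=\lambda\chi\chi_*$. By \eqref{weak} the flux $\int af$ is constant, and it vanishes at $x=1$ because $J_1=\hat J_1$.

If $M_f<M$, then $J_0=J^*$, which is impossible. If $M_f>M$, then $J_0=0$. Since the flux vanishes, this gives $f(0)=0$. By \eqref{duh}, $\Gamma$ then gives no mass to $\{v_1<0\}$, and neither does $f$. Using again that the flux vanishes, we get $f=0$, a contradiction. Therefore $M_f=M$, and $f$ is a $(\delta,\kappa)$-solution.

\step3 It remains to choose $R$. In this step, constants do not depend on $R$. Let $Y=J_0+J_1+A$. By \eqref{en}--\eqref{wall}, $m_{1,2}(0)\le CY$. Since $|a|\le2\jb v$, the estimate \eqref{H} yields
\[
m_3+m_{3/2,\,3/2}~\le~2m_{2,1}+m_{3/2,\,3/2}~\le~CY\qquad\hbox{on }[0,1].
\]
By \eqref{wall}, \eqref{H} and H\"older's inequality,
\[
J_i\le C\int_0^1m_2\,dx\le CY^{2/3},\qquad A\le M^{1/3}\Bigl(\int_0^1\rho_{3/2}\,dx\Bigr)^{2/3}\le C\delta^{-1}Y^{2/3}.
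\]
Thus $Y\le C\delta^{-3}$, and $\int b^{3/2}f\le C_\delta$ for all $x$. Since $b\ge\jb v$, for $R$ large enough we have $\lambda\equiv1$ and \eqref{tail} holds.
\end{proof}

\section{A priori bounds}

Throughout this section, $f$ is either one of the approximations in Lemma~\ref{l:app}, or an exact solution, in which case $\delta=0$ and $\kappa=1$. Define
\[
P~\doteq~\max_{[0,1]}m_2,\qquad y~\doteq~\min_{[0,1]}m_{9/8},\qquad \omega~\doteq~\max_{i=0,1}\frac{4T_i+|U_i|^2}{\sqrt{T_i}}\,.
\]
The symbol $\lesssim$ stands for an inequality up to a constant depending only on $M$ and on an upper bound for $\omega$. By \eqref{H} and \eqref{wall},
\begin{equation}\label{Py}
P\lesssim\min_{[0,1]}m_2,\qquad \max_{[0,1]}m_{9/8}+\int_0^1D_{9/8}\,dx\lesssim y,\qquad \I\lesssim\omega P .
\end{equation}
In particular $y>0$. We first bound the pressure, and show that the flow rate can be large only if $y$ is small.

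\begin{lemma}\label{l:P}
One has
\begin{equation}\label{PA}
P+y\lesssim1,\qquad\quad A+\max_{[0,1]}m_{2,1}\lesssim y^{-2},\qquad\quad \min_{[0,1]}m_1\gtrsim y^{8/7}.
\end{equation}
\end{lemma}

\begin{proof}
\step1 Let $\beta\in\{9/8,\,2\}$. From $|a_*|\le|w|+|a|$ and \eqref{tail} it follows that
\[
m_\beta\,\rho_1=\iint|a_*|^\beta\jb v\,ff_*~\le~\delta+2D_{\beta,1}+2\rho\,m_{\beta,1}.
\]
Integrating in $x$ and using \eqref{H} with $k=1$, we obtain
\begin{equation}\label{prod}
A\,\min m_\beta+\max m_{\beta,1}~\lesssim~1+m_{\beta,1}(0)+\int_0^1m_{\beta-1}\,dx~\lesssim~1+P+m_{\beta,1}(0).
\end{equation}
Moreover, \eqref{en} and \eqref{Py} give $\E\lesssim P+A$.

\step2 Take $\beta=2$. Since $|a||v|\le2|v|^2+|a|$, we have $m_{2,1}(0)\le2P+2\E$. Therefore
\begin{equation}\label{P1}
PA+\max m_{2,1}~\le~C_0\,(1+P+A),
\end{equation}
for some $C_0\ge1$. If $P\ge2C_0$, this implies $A\lesssim1$ and $\max m_{2,1}\lesssim P$. In that case
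\[
P^2~\lesssim~\Bigl(\int_0^1m_2\,dx\Bigr)^2~\le~\int_0^1m_1\,dx\int_0^1m_3\,dx~\lesssim~A\,\max m_{2,1}~\lesssim~P .
\]
Hence $P\lesssim1$ in all cases, and $y\le M^{7/16}P^{9/16}\lesssim1$.

\step3 Take $\beta=9/8$. Since $m_{5/4}\le m_{9/8}+m_2\lesssim1$, the Cauchy--Schwarz inequality gives
\[
m_{9/8,\,1}(0)~\le~m_{9/8}(0)+m_{5/4}(0)^{1/2}\,\E^{1/2}~\lesssim~1+A^{1/2}.
\]
By \eqref{prod}, $yA\lesssim1+A^{1/2}$, so that $A\lesssim y^{-2}$. The bound on $m_{2,1}$ follows from \eqref{P1}. Finally, $y\le m_{9/8}\le m_1^{7/8}m_2^{1/8}$ yields the last inequality in \eqref{PA}.
\end{proof}

A lower bound for $y$ will be derived from the action of the force. Given a closed interval $I\subseteq[0,1]$, set
\[
Z(I)~\doteq~\int_I\rho^2\,dx .
\]
By \eqref{marg}, H\"older's inequality and \eqref{Py}, the collisions taking place in $I$ contribute to $\Gamma$ a measure with
\begin{equation}\label{src}
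\hbox{marginal}~\le~Z(I),\qquad\qquad\hbox{total mass}~=~\int_ID_1\,dx~\lesssim~y^{8/9}Z(I)^{1/9}.
\end{equation}
Let $\Gamma_I$ be the part of the source that reaches $I$. More precisely, $\Gamma_I$ is $\Gamma$ multiplied by the exponential factor in \eqref{duh}, evaluated at the first time $t\ge0$ when $z+ta\in I$. If there is no such time, the factor is zero.

\begin{lemma}\label{l:Z}
Assume that the marginal $\gamma$ of $\Gamma_I$ satisfies $\gamma\le K$ and $\int\gamma\le N$. Then
\begin{equation}\label{Z}
Z(I)-\delta~\lesssim~y^{2/5}\,K^{3/4}\,N^{9/20}.
\end{equation}
\end{lemma}

\begin{proof}
\step1 Let $r>0$. Consider two flights, starting from $(z,v)$ and $(z_*,v_*)$. At the point $x$, their second velocity components differ by
\[
v_2+\frac{x-z}a-v_{*2}-\frac{x-z_*}{a_*}\,.
\]
This is an affine function of $x$. The set of $x\in[0,1]$ where its absolute value is at most $r$ has measure not larger than
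\[
\min\Bigl\{1,\,\frac{2r|aa_*|}{|a-a_*|}\Bigr\}~\le~\Bigl(\frac{2r|aa_*|}{|a-a_*|}\Bigr)^{3/4}.
\]
Insert \eqref{duh} for both $f$ and $f_*$, and use $|a|\ge|v_1|$, $|a-a_*|\ge|v_1-v_{*1}|$. This gives
\begin{equation}\label{near}
\int_I\iint_{|w|\le r}ff_*\,dx~\le~(2r)^{3/4}\iint\frac{u(s)\,u(s_*)}{|s-s_*|^{3/4}}\,ds\,ds_*\,,\qquad u(s)\doteq\frac{\gamma(s)}{|s|^{1/4}}\,.
\end{equation}

\step2 By the Hardy--Littlewood--Sobolev inequality on the line \cite[Theorem~4.3]{LL}, the last double integral is at most $C\|u\|_{L^{8/5}}^2$. Splitting the next integral at $|s|=N/K$, we find
\[
\|u\|_{L^{8/5}}^{8/5}~\le~K^{3/5}\int\gamma(s)\,|s|^{-2/5}\,ds~\le~CKN^{3/5}.
\]
Hence the left side of \eqref{near} is at most $Cr^{3/4}K^{5/4}N^{3/4}$.

\step3 By \eqref{tail}, $\iint_{|w|>r}ff_*\le\delta+r^{-9/8}D_{9/8}$. Recalling \eqref{Py}, we conclude that
\[
Z(I)-\delta~\lesssim~r^{-9/8}\,y+r^{3/4}K^{5/4}N^{3/4}.
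\]
Choosing $r$ so that the two terms are equal, we obtain \eqref{Z}.
\end{proof}

\section{Existence of steady flows}

\begin{theorem}\label{t:ex}
Let $g,M,T_0,T_1>0$ and $U_0,U_1\in\{0\}\times\R^2$ be arbitrary. Then the problem \eqref{BE}, \eqref{BC}, \eqref{mass} has a solution $f$ in the sense of Definition~\ref{d:sol}. For every $x\in[0,1]$ one has $f(x,v)>0$ for a.e.~$v$.
\end{theorem}

\begin{proof}
Let $f=f^\delta$ be given by Lemma~\ref{l:app}. In this proof, constants may depend on all the data and on the order $k$ of a moment, but not on $\delta$. Each estimate is meant for $\delta$ sufficiently small, depending on $k$.

\step1 We apply Lemma~\ref{l:Z} with $I=[0,1]$, so that $\Gamma_I=\Gamma$. Write $Z=Z([0,1])$, and note that $M^2\le Z<\infty$. By \eqref{wall} and \eqref{Py}, the wall sources have marginal and total mass $\lesssim J_0+J_1\lesssim y\lesssim1$. In view of \eqref{src}, we can take $K\lesssim Z$ and $N\lesssim y^{8/9}Z^{1/9}$. For $\delta\le M^2/2$, the estimate \eqref{Z} becomes $Z\lesssim y^{4/5}Z^{4/5}$. Therefore
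\[
M^2~\le~Z~\lesssim~y^4~\lesssim~1 .
\]
This bounds $Z$ from above and $y$ from below. By Lemma~\ref{l:P},
\begin{equation}\label{b1}
Z+A+\max m_{2,1}\lesssim1,\qquad\qquad m_1\gtrsim1,\qquad\qquad\rho\ge m_1^2/m_2\gtrsim1 .
\end{equation}

\step2 Next, we bound the collision frequency from below. By \eqref{duh}, the marginal of $f(x)$ is at most $K/|a|$. Hence $\rho\le2K\ln(1+1/\delta)+m_2$, and $\delta\rho\to0$ uniformly. Since $\int af=0$, each of the half spaces $\{\pm v_1>0\}$ carries one half of $m_1$. Counting only collisions with molecules moving in the opposite direction, and using \eqref{tail}, we find
\begin{equation}\label{nu}
\nu(x,v)~\ge~\tfrac12m_1(x)-\delta\rho(x)-\delta~\ge~2c_0~>~0\qquad\hbox{for }|v|\le R .
\end{equation}
A flight lasts at most $1/\delta\le R/2$. If its current velocity satisfies $|v|\le R/2$, then \eqref{nu} has been valid since its beginning. Since $\jb{v+te_2}^ke^{-c_0t}\lesssim\jb v^k$, from \eqref{duh} and \eqref{marg} we deduce, for $0<\ve\le1$,
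\begin{equation}\label{conv}
\int_{|v_1|\le\ve,\ |v|\le R/2}\jb v^kf(x)~\lesssim~\ve+\int_0^1W_\ve(x-z)\,\rho(z)\rho_k(z)\,dz,\qquad W_\ve(z)\doteq\int_\delta^{\delta+\ve}e^{-c_0|z|/s}\,\frac{ds}s\,.
\end{equation}
Here $\|W_\ve\|_{L^1(\R)}=2\ve/c_0$. Moreover $W_1(z)\lesssim1+|\ln|z||$ on $[-1,1]$, so that $W_1$ is bounded in $L^p(-1,1)$ for every $p<\infty$.

\step3 For $k=0,1$, the velocities left out of \eqref{conv} with $\ve=1$ are controlled by $m_{2,1}$ and by \eqref{tail}. Hence
\begin{equation}\label{boot}
\rho_k~\lesssim~1+W_1*(\rho\,\rho_k),
\end{equation}
where functions of $x$ are extended by zero outside $[0,1]$. Take $k=0$. By \eqref{b1}, $\rho^2$ is bounded in $L^1$. Young's inequality bounds $\rho$ in $L^4$, and a second application bounds $\rho$ in $L^\infty$. Now take $k=1$. Since $\rho_1$ is bounded in $L^1$, the same argument bounds it in $L^2$ and then in $L^\infty$. Returning to \eqref{conv}, we conclude that
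\begin{equation}\label{b2}
\rho_1(x)\lesssim1,\qquad\qquad\int_{|v_1|\le\ve}f(x)~\lesssim~\ve+\delta .
\end{equation}

\step4 We claim that $\max\rho_k\lesssim1$ for every $k$. Let $k\ge3$, and use $\jb v^k$ in \eqref{weak}. By \eqref{pov}, \eqref{b2}, and the inequality $\int\chi f\ge\rho-\delta\gtrsim1$, the collision term is at most
\[
C\int\chi\jb v^kf-c\int\chi\jb v^{k+1}f .
\]
The force term is at most $k\rho_{k-1}$. Up to a constant, the negative term absorbs the positive one, together with any fixed multiple of $\int_{|v|\le R}\jb v^{k-1}f$. The moments emitted by the walls are bounded. Therefore
\[
X~\doteq~m_{1,k}(0)+m_{1,k}(1)+\int_0^1\rho_{k-1}\,dx~\lesssim~1+\int_0^1\!\!\int_{|v|>R}\jb v^{k-1}f\,dx .
\]
By \eqref{H} and $R\ge\delta^{-4}$, the last integral is at most
\[
\delta^{-3/2}R^{-1/2}\max m_{3/2,\,k-1/2}~\lesssim~\delta^{1/2}X .
\]
Since $X$ is finite, we get $X\lesssim1$. In turn, \eqref{H} gives $\max m_{2,k-1}\lesssim X\lesssim1$.

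As $k$ is arbitrary, all the quantities $\int\rho_k\,dx$ and $\max m_{2,k}$ are bounded. In addition,
\[
\int_{|v|>R/2}\jb v^kf~\le~2\delta^{-2}R^{-1}m_{2,k+1}~\lesssim~1 .
\]
Thus \eqref{boot} holds for every $k$, and the claim follows as in step \textbf{3}.

\step5 We now let $\delta\to0$. If $\varphi\in C_c^1(\{v_1\ne0\})$, then \eqref{weak}, applied to $\varphi/a$, shows that the functions $\int\varphi f^\delta$ are uniformly Lipschitz continuous. By \eqref{b2} and step \textbf{4}, along a subsequence we have $J_i^\delta\to J_i$ and $f^\delta(x)\to f(x)$ weakly for every $x$, with convergence of all moments. The limit is weakly continuous and has bounded moments. It satisfies \eqref{mass} and
\begin{equation}\label{lim}
\int v_1f(x)=0,\qquad\qquad\int_{|v_1|\le\ve}f(x)\lesssim\ve,\qquad\qquad J_i=\tfrac12m_1(i)>0 .
\end{equation}
For every $z$, the gain terms converge weakly and the collision frequencies converge locally uniformly in $v$. Their limits are given by \eqref{Q}, with $\kappa=1$. By dominated convergence, \eqref{duh} holds with $a=v_1$ for all $\varphi\in C_c(\{v_1\ne0\})$. Since neither side charges $\{v_1=0\}$, $f$ is a $(0,1)$-solution.

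\step6 We show that $f$ is absolutely continuous. Split the measure $f(x)\,dx$ as $f_{ac}(x)\,dx+f_s(x)\,dx$, according to its Lebesgue decomposition on $[0,1]\times\R^3$. Let $\Gamma_s$ be the part of $\Gamma$ obtained by replacing $f(v)f(v_*)$ with $f_s(v)f(v_*)$ in \eqref{Q}.

For fixed $v_*$ and $\sigma$, the map $v\mapsto v'$ has Jacobian $\frac18(1+\sigma\cdot w/|w|)$, which is nonzero a.e. Hence $\Gamma-\Gamma_s$ is the sum of the wall sources and of an absolutely continuous measure. Its contribution to \eqref{duh} is absolutely continuous, for every $x$. It follows that $f_s\,dx$ is dominated by the contribution of $\Gamma_s$. Integrating this inequality against $\nu$, we obtain
\[
\int d\Gamma_s~=~\int_0^1\!\!\int\nu f_s\,dx~\le~\int\Bigl(1-\exp\Bigl\{-\int_0^{\tau}\nu(z+tv_1,\,v+te_2)\,dt\Bigr\}\Bigr)\,d\Gamma_s(z,v),
\]
where $\tau=\tau(z,v)$ is the time needed to reach a wall. For $v_1\ne0$ the last integrand is strictly less than $1$. Since $\Gamma_s$ is finite, we conclude that $\Gamma_s=0$. Thus $f(x)\in L^1(\R^3)$ for every $x$.

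\step7 By \eqref{duh} and \eqref{lim}, $f$ satisfies \eqref{BE} and \eqref{BC}. It is positive, because $J_0,J_1>0$. For $\ve>0$, the map $x\mapsto f(x,v+(x/v_1)e_2)$ is Lipschitz continuous with values in $L^1(\{|v_1|\ge\ve\})$, since $Q(f,f)$ is bounded in $L^1(\R^3)$. By the continuity of translations, $x\mapsto f(x)$ is continuous with values in the same space. Together with \eqref{lim} and the moment bounds, this gives continuity in every space $L^1(\jb v^kdv)$.
\end{proof}

\section{Dependence on the force $g$}

We now return to the original variables and let the force become large. Taking $\varphi=v_1$ in \eqref{weak}, one sees that for an exact solution the normal pressure $P=\int v_1^2f\,dv$ does not depend on $x$.

\begin{theorem}\label{t:law}
For every $M>0$ there exist constants $c,C,C_1>0$, depending only on $M$, with the following property. If
\begin{equation}\label{large}
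g~\ge~C_1\max_{i=0,1}\frac{(4T_i+|U_i|^2)^2}{T_i}\,,
\end{equation}
then every solution of \eqref{BE}, \eqref{BC}, \eqref{mass} satisfies
\begin{equation}\label{law}
c\sqrt g\le\Phi\le C\sqrt g,\qquad cg\le P\le\int_0^1\!\!\int|v|^2f\,dv\,dx\le Cg,\qquad\min_{[0,1]}\rho\ge c .
\end{equation}
\end{theorem}

After the rescaling \eqref{scale}, the wall temperatures tend to zero as $g\to\infty$. The marginals of the wall sources are then no longer uniformly bounded, and the lower bound on $y$ found in Section~5 degenerates. To recover it, we apply Lemma~\ref{l:Z} away from the walls.

\begin{proof}
Rescale so that $g=1$. Condition \eqref{large} becomes $\omega\le C_1^{-1/2}$. We take $C_1\ge1$, so that all constants below depend only on $M$.

\step1 The marginal $\gamma_0$ of the entire source $\Gamma$ satisfies
\begin{equation}\label{g0}
\sup_s\,|s|^{9/8}\gamma_0(s)+\int|s|^{1/8}\gamma_0(s)\,ds~\lesssim~y .
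\end{equation}
Indeed, $|v_1'|\le|v_1|+|w|$. By Lemma~\ref{l:coll}(i), collisions thus contribute to each of the two terms at most
\[
\int_0^1\!\!\iint(|v_1|+|w|)^{9/8}ff_*\,dx~\lesssim~\max m_{9/8}+\int_0^1D_{9/8}\,dx~\lesssim~y .
\]
The source at the wall $x=i$ has marginal $J_i|s|T_i^{-1}e^{-s^2/2T_i}$ on a half line. Its contribution is $\lesssim J_iT_i^{1/16}\lesssim y$, by \eqref{wall}.

\step2 For $0<d\le1/2$, let $I_d=[d,1-d]$, and define
\[
X~\doteq~\sup_d~d^{9/10}Z(I_d).
\]
This is finite, because $\rho$ is bounded. Splitting the channel dyadically according to the distance from the walls, we find
\[
M~\le~\sum_{n\ge2}\bigl(2^{1-n}Z(I_{2^{-n}})\bigr)^{1/2}~\lesssim~X^{1/2}.
\]
Choose $d$ such that $d^{9/10}Z(I_d)\ge X/2$, and write $Z=Z(I_d)$. Then
\begin{equation}\label{dZ}
Z(I_{d/2})\le4Z,\qquad\qquad1\le d^{-1}\lesssim Z^{10/9}.
\end{equation}

\step3 We estimate the source that reaches $I_d$. The part located in $I_{d/2}$ is controlled by \eqref{src}. All other flights must first cover a distance at least $d/2$. As in \eqref{nu}, Lemma~\ref{l:P} gives $\nu\ge m_1/2\ge H$, where $H$ is a constant multiple of $y^{8/7}$. These flights are therefore damped by a factor
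\[
e^{-Hd/2|v_1|}~\lesssim~\min\Bigl\{\Bigl(\frac{|v_1|}{Hd}\Bigr)^{9/8},\ \Bigl(\frac{|v_1|}{Hd}\Bigr)^{1/8}\Bigr\}.
\]
By \eqref{g0}, \eqref{dZ} and $y\lesssim1$, Lemma~\ref{l:Z} applies to $I_d$ with
\begin{align*}
K&~\lesssim~Z+y\,(Hd)^{-9/8}~\lesssim~y^{-2/7}Z^{5/4},\\
N&~\lesssim~y^{8/9}Z^{1/9}+y\,(Hd)^{-1/8}~\lesssim~y^{6/7}Z^{5/36}.
\end{align*}
It yields
\[
Z~\lesssim~y^{\frac25-\frac3{14}+\frac{27}{70}}\,Z^{\frac{15}{16}+\frac1{16}}~=~y^{4/7}Z .
\]
Since $0<Z<\infty$, we conclude that $y\gtrsim1$.

\step4 From Lemma~\ref{l:P} and the inequality $y\le M^{7/16}P^{9/16}$ it now follows that
\[
1\lesssim P\lesssim1,\qquad\qquad|\Phi|+\max m_{2,1}\lesssim1 .
\]
Choose $\ell\lesssim1$ so that $m_{2,1}/\ell\le P/2$. Then, for every $x$,
\[
\rho(x)~\ge~n(x)\doteq\int_{|v|\le\ell}f~\ge~\frac{P}{2\ell^2}~\gtrsim~1 .
\]
Integrating the inequality $|v|^2\le2|w|^2+2\ell^2$ against $ff_*$ over $\{|v_*|\le\ell\}$, we obtain $\int|v|^2f\le2D_2/n+2\ell^2\rho$. By \eqref{H}, the integral of the right side over $[0,1]$ is $\lesssim1$.

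\step5 It remains to bound the flow rate from below. By \eqref{H} with $\beta=3$, $k=0$, and by H\"older's inequality,
\[
\E~\ge~m_3(0)~\gtrsim~\int_0^1m_3\,dx~\ge~M^{-1/2}P^{3/2}~\gtrsim~1 .
\]
On the other hand, $\I\lesssim\omega$ by \eqref{Py}. If $C_1$ is large enough, \eqref{en} gives $\Phi=\E/2-\I\gtrsim1$. Undoing the rescaling \eqref{scale}, we obtain \eqref{law}.
\end{proof}

\section{Concluding remarks}

By the balance of momentum, the total drag exerted by the walls equals $gM$. Theorem~\ref{t:law} thus says that, under strong forcing, the drag is comparable to the \emph{square} of the flow rate, in contrast with the linear law of Poiseuille. The mean velocity and the thermal speed are both of order $\sqrt g$. For a given mass, the mean Mach number of a steady flow remains bounded, however large the force.

Three questions are not settled by our analysis.
\begin{itemize}
\item[(i)] We do not prove uniqueness or stability. The bounds \eqref{law} apply to all solutions in the sense of Definition~\ref{d:sol}, but we do not know whether $\Phi/\sqrt g$ has a limit.
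\item[(ii)] Our constant in \eqref{H} grows exponentially with $M$. Solutions exist at every Knudsen number, but the present estimates do not identify their hydrodynamic limit as $M\to\infty$.
\item[(iii)] The hard-sphere kernel is used in \eqref{key} and \eqref{marg}. For softer interactions the mean free path depends on the speed, the rescaling \eqref{scale} no longer preserves $M$, and the behavior for large $g$ may be different.
\end{itemize}

\end{document}
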